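# The stable Rokhlin conjecture and Akbulut's conjecture on quotients by complex conjugation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Arnold surfaces of every nonsingular real plane curve of even degree with real points become standard after adding unknotted projective planes of one fixed sign. This proves Finashin's conjecture that quotients of real double planes by complex conjugation become standard after blowing up. We also prove Akbulut's conjecture for all compact Kähler surfaces with real points: the Seiberg–Witten invariants of the quotient vanish whenever $b^+>1$.

## 1. Introduction

The quotient $Y=X/\sigma$ of a compact complex surface by an antiholomorphic involution is a smooth oriented 4-manifold. For example, $\mathbb{CP}^2/\mathrm{conj}=S^4$.

Let $f$ be a real ternary form of degree $d=2k$ whose zero set $A_f\subset\mathbb{CP}^2$ is nonsingular. Let $Y_f$ be the quotient of the double plane $w^2=f$ by complex conjugation. It is the double cover of $S^4$ branched along the *Arnold surface*
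$$\mathfrak A_f=(A_f/\mathrm{conj})\cup\{x\in\mathbb{RP}^2: f(x)\le 0\}.$$
The two Arnold surfaces of the curve are $\mathfrak A_f$ and $\mathfrak A_{-f}$.

Assume that $f$ is positive somewhere, that is, that the double plane has real points. Finashin [F3] lists four conjectures, in decreasing order of strength.

1. (Rokhlin) $\mathfrak A_f$ is *standard*: it is a connected sum of unknotted tori or of unknotted projective planes.
2. (Complete decomposability) $Y_f$ is a connected sum of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$.
3. (Finashin's blow-up stable, or BUS, conjecture) Some blow-up of $Y_f$ is such a connected sum.
4. (Akbulut) The Seiberg–Witten invariants of $Y_f$ vanish if $b^+(Y_f)>1$.

The last conjecture is also posed for general real surfaces; see [DK, §3.2].

**Previous results.** To my knowledge, the best results were the following.

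- Complete decomposability was known for K3 surfaces (Donaldson [Do]), for double planes branched along maximal nests (Akbulut [Ak]), and for simply connected quotients of rational and Enriques surfaces (Finashin [F2]).
- Rokhlin's conjecture was known for perturbations of generic real line arrangements and for some related families [F1].
- The BUS conjecture was known for small perturbations of a union of two transverse nonsingular real curves [F3].
- Apart from special families such as these, vanishing was known when the real locus has an orientable component of genus at least 2 ([F1, Corollary 4.8], [CH]). Wang [Wa] proved it for free involutions of minimal surfaces of general type.

**New results.** Let $P\subset S^4$ be the unknotted projective plane whose double branched cover is $\overline{\mathbb{CP}}{}^2$.

**Theorem A.** *Let $f$ be any nonsingular real ternary form of degree $2k$ that is positive somewhere, and put $n=3k(k-1)+1$. Then $\mathfrak A_f\,\#\,nP$ is standard. Consequently $Y_f\,\#\,n\overline{\mathbb{CP}}{}^2$ is diffeomorphic to a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$, and the BUS conjecture holds.*

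Theorem A follows from a result about real plane curves. Call a real form *uninodal* if its complex curve has exactly one singular point and that point is a node. The node is then real, and it is a saddle, a local minimum or a local maximum of the form. Uninodal forms constitute smooth hypersurfaces in the space of real forms, which we call *walls* of these three types. The other singular forms have codimension at least 2.

**Theorem B.** *Let $f$ be a nonsingular real ternary form of even degree that is positive somewhere. There is a form $g\ge0$, whose complex curve has at most nodes, such that $f$ can be joined to forms arbitrarily close to $g$ by paths that meet the discriminant only in saddle walls.*

*Consequently, any two such forms $f$ of the same degree are joined by a generic path that crosses no wall of maximum type.*

Walls of maximum type produce rational blow-downs of $Y_f$, and they are the obstacle identified in [F3, §3.1]. Whether one can avoid crossing them even in one direction was left open for $d\geq 8$ in [F1, §4].

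**Theorem C.** *Let $X$ be a compact Kähler surface with $p_g(X)\ge1$, and let $\sigma$ be an antiholomorphic involution with nonempty fixed set. For every spin$^c$ structure on $Y=X/\sigma$ there are a metric and a perturbation for which the Seiberg–Witten equations have no solutions. In particular, if $b^+(Y)=p_g(X)>1$, all Seiberg–Witten invariants of $Y$ vanish.*

Nothing is assumed about the fundamental group, minimality, or the topology of the real locus. By Taubes' theorem [Ta], if $p_g(X)>1$ then $Y$ has no symplectic structure compatible with its orientation.

Thus conjectures 3 and 4 are proved in full. I do not prove conjectures 1 and 2 without stabilization.

**Methods.** For Theorem B we use real periods as coordinates on the space of curves. This idea comes from Krichever's real-normalized differentials [GK] and from Kenyon and Okounkov's use of areas of ovals [KO]. Flows and energies that drive real periods to zero appear in the construction of Boutroux curves [Be, EO]. The new step is an integration-by-parts formula on a region bounded by the walls where ovals are born or die (Proposition 4.1). It lets us ignore all more degenerate curves.

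For Theorem C we combine Witten's perturbation by a holomorphic 2-form [Wi] with a holonomy estimate around the real locus. Smoothing cone metrics in gauge theory is a known technique; see [Le]. Section 6 is independent of Sections 2–5.

## 2. Theorem B implies Theorem A

We use two results of Finashin.

- [F1, Theorem 3.1] Both Arnold surfaces of a small perturbation of $2k$ generic real lines are standard.
- [F1, Theorem 4.1 and Corollaries 4.4, 4.5] Crossing a wall of saddle or minimum type, in the direction in which $e(f)=\chi(\{f\ge0\})$ increases by one, replaces $\mathfrak A_f$ by $\mathfrak A_f\#P$. This operation preserves standardness.

By Theorem B, join $f=f_0$ to a perturbed line arrangement $f_1$ by a generic path $f_t$ with no wall of maximum type. Let $e^*$ be the largest value of $e$ on the nonsingular forms of the path. The type of $\mathfrak A_{f_t}\#(e^*-e(f_t))P$ does not depend on $t$, and it is standard for $t=1$.

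Petrovsky's inequality $|2e-1|\le 3k(k-1)+1$ (see [DK]) gives $e^*-e(f)\le n$. Hence $\mathfrak A_f\#nP$ is standard. Taking double branched covers gives the statement about $Y_f$. ∎

## 3. Period coordinates

"Definable" means definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$. We use triangulation, Hardt triviality, curve selection, and the fact that definable functions are $C^1$ almost everywhere [vdD]. We also use the following two facts.

**(O1)** An absolutely convergent integral of a semialgebraic function over the fibres of a semialgebraic family is a definable function of the parameters [CLR].

**(O2)** Stokes' formula holds on compact definable chains, with absolutely convergent integrals, for forms $g_0\,dg_1\wedge\dots\wedge dg_r$ with the $g_i$ continuous and definable. Indeed, by [CP] there is a definable triangulation in which all the $g_i$ are $C^1$.

### 3.1. A double cover of the curve

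Use coordinates $(x:y:s)$. Let $V$ be the affine space of real forms of degree $d$ with $f(0,0,1)=1$, and fix an orientation and a Euclidean metric on it. Put
$$N=\dim V=\tfrac12d(d+3),\qquad m=N-2d=\tfrac12d(d-1).$$
Let $b(f)\in\mathbb C^d=\mathbb R^{2d}$ be the coefficient vector of the monic polynomial $f(\frac12,-\frac i2,s)$. The fibres of the affine map $b$ are parallel to the $m$-dimensional space $T$ of forms divisible by $x^2+y^2$, so $b$ is onto. Let $U\subset V$ be the open set where this polynomial has distinct roots $a_1,\dots,a_d$. For $f\in U$ the curve $A_f$ is reduced. Let $\delta(f)$ be its total delta invariant.

We may assume that the form in Theorem B lies in $U$. To arrange this, choose a real point where the form is positive and a non-real line through that point transverse to the curve. A real change of coordinates takes them to $(0:0:1)$ and $y=-ix$.

For a form $h$, put
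$$\hat h(z,s)=h\Big(\frac{z+z^{-1}}2,\frac{z-z^{-1}}{2i},s\Big),\qquad (z,s)\in\mathbb C^*\times\mathbb C.$$
Define
$$\iota(z,s)=(-z,-s),\qquad c(z,s)=(1/\bar z,\bar s),\qquad \lambda=s\,\frac{dz}{iz}.$$
Then $\iota^*\lambda=-\lambda$ and $c^*\lambda=\bar\lambda$.

For $f\in U$, the polynomial $\hat f$ is monic of degree $d$ in $s$. As $z\to\infty$, its roots satisfy
$$s_j=a_jz+e_jz^{-1}+O(z^{-3}),\tag{1}$$
locally uniformly in $f$. Applying $c$ gives the expansions at $z=0$.

Let $C_f$ be the curve $\hat f=0$, compactified by $2d$ smooth points "at infinity". It is a double cover of $A_f$ with deck transformation $\iota$, branched exactly at these points. Let $\tilde C_f$ be its normalization. For $C=C_f$ or $\tilde C_f$, set
$$\mathcal H(C)=\{\xi\in H^1(C;\mathbb R): c^*\xi=\xi,\ \iota^*\xi=-\xi\}.$$
The normalization of $A_f$ has Euler characteristic $3d-d^2+2\delta(f)$, and each of its components contains branch points. So the $\iota$-anti-invariant part of $H^1(\tilde C_f)$ has dimension $2(m-\delta(f))$. Since $c$ reverses the intersection form,
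$$\dim\mathcal H(\tilde C_f)=m-\delta(f).\tag{2}$$

By (1), $\lambda$ has no residues on $C_f$. Integration over cycles avoiding infinity therefore defines the *period class*
$$\varpi(f)=[\operatorname{Re}\lambda]\in\mathcal H(C_f).$$

Let $U^\circ\subset U$ be the set of nonsingular forms. Over $U^\circ$, the spaces $\mathcal H(C_f)$ and their lattices of integral classes form a local system. The derivative of $\varpi$ in the direction of a form $h$ with $h(0,0,1)=0$ is $[\operatorname{Re}\theta_h]$, where
$$\theta_h=\dot s\,\frac{dz}{iz}=-\frac{\hat h}{\partial_s\hat f}\,\frac{dz}{iz}.$$
This differential is holomorphic away from infinity. If $h\in T$, then all $\dot a_j$ vanish and it is holomorphic everywhere.

**Lemma 3.1.** *The pair $(b,\varpi)$ is a system of local coordinates on $U^\circ$.*

*Proof.* Suppose $h$ is in the kernel of the derivative. Then $\theta_h$ is holomorphic and has purely imaginary periods, so it vanishes. Thus $\hat h$ vanishes on $C_f$. Its degree in $s$ is less than $d$, so $h=0$. The dimensions agree by (2). ∎

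Write $\varpi_1,\dots,\varpi_m$ for the coordinates of $\varpi$ in a locally constant integral basis. Define a volume form on $U^\circ$ by
$$\mu=\pm\, db_1\wedge\dots\wedge db_{2d}\wedge d\varpi_1\wedge\dots\wedge d\varpi_m,$$
with the sign that makes it positive. It does not depend on the basis.

Finally, let $\operatorname{ar}(f)$ be the area of the bounded region
$$\{(t,s)\in(\mathbb R/2\pi\mathbb Z)\times\mathbb R:\ \hat f(e^{it},s)<0\}.$$
This function is continuous and definable on $U$, and it vanishes exactly when $f\ge0$. On this cylinder $\lambda=s\,dt$. So for $f\in U^\circ$,
$$\operatorname{ar}(f)=\langle\varpi(f),\mathbb RC_f\rangle,\tag{3}$$
where $\mathbb RC_f=\operatorname{Fix}(c)\cap C_f$ is oriented as the boundary of the region.

### 3.2. The contracting field

Define a vector field $Z_*$ on $U^\circ$ by $\dot b=0$, $\dot\varpi=-\varpi$. Then
$$\operatorname{div}_\mu Z_*=-m,\qquad Z_*\operatorname{ar}=-\operatorname{ar}.\tag{4}$$

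**Lemma 3.2.** *There is a continuous definable function $\mathcal E$ on $U$ such that $Z_*\mathcal E\le0$ on $U^\circ$, and such that $\{f: b(f)\in K,\ \mathcal E(f)\le E\}$ is compact for every compact $K\subset b(U)$ and every $E\in\mathbb R$.*

*Proof.* Let $M(r)$ be the mean of $\sum_j|s_j(z)|^2$ over the circle $|z|=r$, and let $|a|^2=\sum|a_j|^2$. Put
$$I=\int_1^\infty\big(M(r)-|a|^2r^2\big)\frac{dr}r,\qquad \mathcal E=I+\operatorname{Re}\sum_j a_je_j .$$
By (1),
$$\sum|s_j|^2-|a|^2|z|^2-2\operatorname{Re}\Big(\frac z{\bar z}\sum a_j\bar e_j\Big)=O(|z|^{-2}),$$
and the last term on the left has mean zero on circles. So $I$ is an absolutely convergent integral of a semialgebraic function. Hence $\mathcal E$ is continuous, and it is definable by (O1).

*Compactness.* The functions $\sum|s_j|^2$ and $\sum|s_j/z|^2$ are subharmonic on $\mathbb C^*$. Therefore $M(r)$ and $M(r)/r^2$ are convex in $\log r$. The first is invariant under $r\mapsto1/r$, and the second tends to $|a|^2$ as $r\to\infty$. It follows that $M(r)\ge M(1)$ and $M(r)\ge|a|^2r^2$. Integrating only over $0\le\log r\le1$ gives $I\ge M(1)-4|a|^2$.

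The Laurent polynomial $\sum s_j^2$ has constant term $2\sum a_je_j$, so $|\sum a_je_j|\le M(1)/2$. Thus
$$\mathcal E\ge\tfrac12M(1)-4|a|^2.$$
A bound on $M(1)$ bounds $\int_{|z|=1}|q_l|^{2/l}$, where $q_l(z)$ is the coefficient of $s^{d-l}$ in $\hat f$. Each $q_l$ lies in a fixed finite-dimensional space, so $f$ is bounded. This proves compactness.

*Monotonicity.* Let $\theta=\theta_h$ for $h=Z_*(f)$. It is holomorphic, and $\operatorname{Re}(\lambda+\theta)=du$ for a single-valued function $u$ on the finite part of $C_f$. Write $\|\theta\|^2=\int\operatorname{Re}\theta\wedge\operatorname{Im}\theta$ and $C_f^\rho=C_f\cap\{1/\rho\le|z|\le\rho\}$.

The functions $\dot s_j$ are locally square integrable, so we may differentiate under the integral. Using the symmetry $c$, we get
$$2\pi\dot I=\lim_{\rho\to\infty}\int_{C_f^\rho}\operatorname{Re}\lambda\wedge\operatorname{Im}\theta=-\|\theta\|^2+\lim_{\rho\to\infty}\int_{\partial C_f^\rho}u\operatorname{Im}\theta .$$
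On the $j$-th boundary circle over $z=\rho e^{it}$,
$$u=\operatorname{Im}(a_jz)+O(1),\qquad \operatorname{Im}\theta=\big(\operatorname{Im}(\dot e_j/z)+O(\rho^{-3})\big)\,dt.$$
This circle contributes $-\pi\operatorname{Re}(a_j\dot e_j)$ in the limit, and its image under $c$ contributes the same. Hence
$$\dot I=-\frac{\|\theta\|^2}{2\pi}-\operatorname{Re}\sum a_j\dot e_j,$$
and $\dot{\mathcal E}=-\|\theta\|^2/2\pi\le0$. ∎

### 3.3. Constant fields near a singular curve

Fix $f_0\in U$ and put $\delta=\delta(f_0)$. Let $B$ be a union of small disjoint Milnor balls about the singular points of $C_{f_0}$, invariant under $c$ and $\iota$. Let $O$ be a sufficiently small open ball about $f_0$. Over a neighbourhood of $\bar O$, the surfaces $C_f\setminus\operatorname{Int}B$ form a smooth family. Trivialize it equivariantly, preserving the points at infinity.

The surface $\tilde C_{f_0}$ is obtained from $C_{f_0}\setminus\operatorname{Int}B$ by adding discs. So a basis of $\mathcal H(\tilde C_{f_0})$ is represented by closed 1-forms $\xi_1,\dots,\xi_{m-\delta}$ supported away from $B$, with $c^*\xi_i=\xi_i$ and $\iota^*\xi_i=-\xi_i$. Choose dual cycles $\gamma_i$, with real coefficients, avoiding $B$ and infinity. Transport the forms and the cycles to $C_f$ for $f\in O$, extending the forms by zero over $C_f\cap B$.

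We obtain a real-analytic definable map
$$\Pi:O\to\mathbb R^{N-\delta},\qquad \Pi(f)=\Big(b(f),\ \int_{\gamma_1}\operatorname{Re}\lambda,\ \dots,\ \int_{\gamma_{m-\delta}}\operatorname{Re}\lambda\Big).$$
For $w=(w',w_1,\dots,w_{m-\delta})\in\mathbb R^{N-\delta}$, define a vector field $Z_w$ on $O\cap U^\circ$ by
$$\dot b=w',\qquad\dot\varpi=\sum w_i[\xi_i].$$
It is constant in period coordinates, so $\operatorname{div}_\mu Z_w=0$. Also $Z_w\Pi=w$.

**Lemma 3.3.** *There is a constant $C$ such that $|Z_w|\le C|w|$ throughout $O\cap U^\circ$.*

*Proof.* Let $h=Z_w(f)$, $\theta=\theta_h$ and $\xi=\sum w_i\xi_i$. We have $|\dot a_j|\le C|w|$.

On fixed discs about the points at infinity, let $G$ be the multiple of $z$ or $z^{-1}$ for which $\theta-dG$ is holomorphic. Its coefficients are $O(|w|)$. Let $\chi$ be a fixed cutoff supported in these discs and equal to 1 near their centres.

Then $\theta'=\theta-\chi\,dG$ is a smooth $(1,0)$-form on $C_f$. The form $\theta'-G\,d\chi=\theta-d(\chi G)$ is closed, and its real part is cohomologous to $\xi$. Therefore
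$$\int_{C_f}\big(\operatorname{Re}\theta'-\operatorname{Re}G\,d\chi-\xi\big)\wedge\big(\operatorname{Im}\theta'-\operatorname{Im}G\,d\chi\big)=0 .$$
The forms $G\,d\chi$ and $\xi$ are supported outside $B$, where the conformal structure does not degenerate. So their $L^2$ norms are at most $C|w|$. This gives $\|\theta'\|^2\le C|w|\,\|\theta'\|+C|w|^2$, and hence $\|\theta'\|\le C|w|$.

Fix an annulus of large radius in the $z$-plane over which the roots $s_j$ are distinct for all $f\in\bar O$. On it, the functions $\hat h(z,s_j)=-\dot s_j\,\partial_s\hat f$ have $L^2$ norm at most $C|w|$. Since $\deg_s\hat h<d$, Lagrange interpolation gives $|h|\le C|w|$. ∎

## 4. Integration by parts

The union of $U^\circ$ and the saddle walls in $U$ is an open semialgebraic set. Let $\Omega$ be one of its connected components. Put $\Omega^\circ=\Omega\cap U^\circ$, and let $\bar\Omega$ be the closure of $\Omega$ in $U$.

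**Proposition 4.1.** *Let $(Z,O)$ be either $(Z_*,U)$ or a pair $(Z_w,O)$ from §3.3. Let $\varphi$ be a continuous definable function on $\bar\Omega\cap O$ with compact support. Then*
$$\int_{\Omega^\circ\cap O}\big(Z\varphi+\varphi\operatorname{div}_\mu Z\big)\,\mu=0 .$$

The point is that $\varphi$ need not vanish on $\bar\Omega\setminus\Omega$.

*Proof.* Let $K\subset O$ be a compact semialgebraic neighbourhood of the support of $\varphi$. Choose $\rho$ so large that, for every $f\in K$, the complement of $C_f^\rho=C_f\cap\{1/\rho\le|z|\le\rho\}$ in $C_f$ consists of $2d$ discs.

Triangulate $K$ semialgebraically, compatibly with $\partial K$, $\Omega$, $U^\circ$ and the walls. Arrange that the family $C_f^\rho$ is semialgebraically trivial over each open simplex. Let $\Delta\subset\Omega^\circ$ be an open $N$-simplex. Choosing an integral basis over $\Delta$ gives functions $\varpi_1,\dots,\varpi_m$ on $\Delta$.

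**Step 1: the periods are definable and extend continuously to $\bar\Delta$.** A locally constant homology class over $\Delta$ is represented by a semialgebraic family of cycles $\gamma_f\subset C_f^\rho$. By (O1), $\int_{\gamma_f}\operatorname{Re}\lambda$ is definable.

Let $g\in\bar\Delta$. A neighbourhood of $C_g^\rho$ in the total space of the family retracts onto $C_g^\rho$. Since $\Delta$ is locally connected at $g$, the retraction sends all $\gamma_f$ with $f$ near $g$ to a single class $\gamma_g$.

Let $f_t$, $0<t\le t_1$, be a definable arc in $\Delta$ tending to $g$. The cycles $\gamma_{f_t}$ sweep out a relatively compact definable 2-chain in $[0,t_1]\times\mathbb C^*\times\mathbb C$. Its boundary is $\gamma_{f_{t_1}}$ minus a cycle representing $\gamma_g$. Its area is finite, and so tends to zero with $t_1$. By Stokes' formula, the period tends to $\langle\varpi(g),\gamma_g\rangle$ along the arc. By curve selection,
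$$\lim_{\Delta\ni f\to g}\langle\varpi(f),\gamma_f\rangle=\langle\varpi(g),\gamma_g\rangle.\tag{5}$$

**Step 2: reduction to walls.** On $\Delta$, the form $\alpha=i_Z\mu$ has polynomial coefficients in the coordinates $(b,\varpi)$. By Step 1 and (O2),
$$\int_\Delta\big(Z\varphi+\varphi\operatorname{div}_\mu Z\big)\mu=\int_{\partial\Delta}\varphi\,\alpha .$$
Sum over all $N$-simplices $\Delta\subset\Omega^\circ$. Faces in $\partial K$ contribute nothing, and faces in $U^\circ$ cancel in pairs. Every other $(N-1)$-face $\Gamma$ lies in a wall.

Let $g$ be a generic point of such a face. The curve $C_g$ has two nodes, $p$ and $\iota p$, both fixed by $c$. For $f\in U^\circ$ near $g$, let $\nu$ and $\iota\nu$ be the vanishing cycles on $C_f$.

**Step 3: walls of minimum or maximum type contribute zero.** Near $p$ there are holomorphic coordinates $(u,v)$, depending on $f$, in which $C_f$ is $uv=\epsilon(f)$ with $\epsilon(f)$ real, and $c(u,v)=(\bar v,\bar u)$. Hence $c_*\nu=\nu$.

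For $h=(x^2+y^2)^k$ we have $\hat h=1$. The period $\int_\nu\theta_h$ is real because $c_*\nu=\nu$. As $f\to g$ it tends to $2\pi i$ times a nonzero residue. So evaluation on $\nu$ is a nonzero functional on $\mathcal H(C_f)$, and $\langle\varpi,\nu\rangle=0$ defines a hyperplane in $(b,\varpi)$-space.

By (5), the extended coordinates map a neighbourhood of $g$ in $\Gamma$ into this hyperplane. The field $Z_*$ is tangent to the hyperplane. So is $Z_w$, because $\nu$ lies in $B$, where the $\xi_i$ vanish. Thus $\alpha$ restricts to zero on the hyperplane, and hence on $\Gamma$.

**Step 4: the two sides of a saddle wall cancel.** In this case both simplices adjacent to $\Gamma$ lie in $\Omega^\circ$. The local model is $uv=\epsilon(f)$ with $c(u,v)=(\bar u,\bar v)$, and the two sides correspond to the two signs of $\epsilon$.

Now $c_*\nu=-\nu$, so every class in $\mathcal H(C_f)$ vanishes on $\nu$ and $\iota\nu$. On either side, the equivariant collapsing map $C_f\to C_g$ therefore identifies $\mathcal H(C_g)$ with $\mathcal H(C_f)$, and it identifies their integral lattices.

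Use one integral basis of $\mathcal H(C_g)$ on both sides. The functions $(b,\varpi)$ then agree on the wall by (5), and $Z$ is given by the same formula on both sides. It remains to show that the Jacobian of $(b,\varpi)$ has the same sign on both sides. Then the two forms $\alpha$ agree on $\Gamma$, while the boundary orientations are opposite.

For a cycle $\gamma$ on $C_g$, let $\ell(\gamma)$ count algebraically its passages through $p$ from the branch $v=0$ to the branch $u=0$. Put $\kappa=\ell-\iota^*\ell$. By (2), the surjection $\mathcal H(C_g)\to\mathcal H(\tilde C_g)$ has a one-dimensional kernel, and $\kappa$ spans it.

Choose cycles $\beta_1,\dots,\beta_{m-1}$ avoiding the nodes that give coordinates on $\mathcal H(\tilde C_g)$. Choose a cycle $\beta_m$ with $\kappa(\beta_m)\ne0$. Take all of them away from infinity and lift them to $C_f$. Up to a nonzero constant common to both sides, the Jacobian is the determinant of
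$$T\to\mathbb R^m,\qquad h\mapsto\Big(\operatorname{Re}\int_{\beta_i}\theta_h\Big)_{i=1}^m .$$

The first $m-1$ functionals depend continuously on $f$ across the wall. At $f=g$ they are jointly injective on the hyperplane $\{h\in T:\hat h(p)=0\}$, because for such $h$ the differential $\theta_h$ is holomorphic on $\tilde C_g$. So their common kernel is spanned by a continuously varying $h_f$ with $\hat h_g(p)\ne0$. The determinant is therefore a continuous nonvanishing function times $\operatorname{Re}\int_{\beta_m}\theta_{h_f}$.

On the neck near $p$ we have $\theta_{h_f}=G_f(u,v)\,du/u$. Here $G_f$ is holomorphic and depends continuously on $f$, the number $G_f(0,0)$ is real, and $G_g(0,0)\ne0$. Integrating through the two necks gives
$$\operatorname{Re}\int_{\beta_m}\theta_{h_f}=\kappa(\beta_m)\,G_f(0,0)\log|\epsilon(f)|+O(1).$$
Near $g$ this has the same sign for $\epsilon>0$ and for $\epsilon<0$. ∎

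## 5. Proof of Theorem B

Let $\Omega$ be the component containing the given form, which we now call $f_1$. Put
$$\Sigma=\{f\in\bar\Omega: f\ge0\}=\{f\in\bar\Omega:\operatorname{ar}(f)=0\}.$$

**Lemma 5.1.** *The set $\Sigma$ is nonempty.*

*Proof.* Suppose that $\operatorname{ar}>0$ on $\bar\Omega$. Write $t_+=\max(t,0)$. Choose $E>\mathcal E(f_1)$ and a small $\varepsilon>0$, and put
$$\varphi=\big(\varepsilon-|b-b(f_1)|\big)_+\,(E-\mathcal E)_+\,\operatorname{ar}^{-m-1}.$$
By Lemma 3.2, $\varphi$ is continuous, definable and compactly supported on $\bar\Omega$. By the same lemma and (4),
$$Z_*\varphi+\varphi\operatorname{div}_\mu Z_*\ \ge\ (m+1)\varphi-m\varphi=\varphi$$
almost everywhere. Since $\varphi\ge0$ and $\varphi(f_1)>0$, this contradicts Proposition 4.1. ∎

We next need two classical facts about reduced plane curves of degree $d$.

- The total delta invariant is upper semicontinuous (see [DH]).
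- (Zariski [Za]) The reduced curves, possibly reducible, that have total delta invariant $\delta$ and some singularity other than a node form a constructible set of complex dimension less than $N-\delta$.

**Lemma 5.2.** *The set $\Sigma$ contains a form whose complex curve has at most nodes.*

*Proof.* Suppose not. Choose $f_0\in\Sigma$ with $\delta=\delta(f_0)$ minimal, and apply §3.3 to $f_0$. For $O$ small, every member of $\Sigma\cap O$ has delta invariant $\delta$. By Zariski's theorem, $\Sigma\cap O$ has real dimension less than $N-\delta$. So $\Pi(\Sigma\cap O)$ has measure zero in $\mathbb R^{N-\delta}$.

Since $f_0\ge0$, all its real zeros are singular points. Hence, for $O$ small, $\mathbb RC_f\subset B$ for all $f\in O$. By (3), $Z_w\operatorname{ar}=0$ for every $w$.

Translate $\Pi$ so that $\Pi(f_0)=0$. Fix a closed ball $D=\{|f-f_0|\le\rho\}\subset O$. Choose $w\notin\Pi(\Sigma\cap O)$ so small that $L=C|w|<\rho/4$, where $C$ is the constant of Lemma 3.3. Note that $w\neq0$. Write
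$$\Pi=\psi\,w+\Pi^\perp,\qquad \Pi^\perp\perp w .$$
Then $Z_w\psi=1$ and $Z_w\Pi^\perp=0$.

By the choice of $w$, the function $\operatorname{ar}+|\Pi^\perp|$ is positive on the compact set $\bar\Omega\cap D\cap\{\psi=1\}$. Choose $0<\varepsilon<\rho/2$ smaller than all its values there. Define
$$\varphi=\big(\varepsilon+2L\psi-|f-f_0|\big)_+\,\big(\varepsilon-\operatorname{ar}-|\Pi^\perp|\big)_+$$
on $\bar\Omega\cap D\cap\{\psi\le1\}$, and $\varphi=0$ elsewhere on $\bar\Omega\cap O$.

The first factor vanishes on $\partial D\cap\{\psi\le1\}$, and the second vanishes where $\psi=1$. So $\varphi$ is continuous, definable and compactly supported.

The second factor is constant along $Z_w$. Where $\varphi>0$, the derivative of the first factor along $Z_w$ is at least $2L-L>0$. Thus $Z_w\varphi\ge0$ almost everywhere, with strict inequality almost everywhere on $\{\varphi>0\}$. This set meets $\Omega^\circ$ in a nonempty open set, because $\varphi(f_0)=\varepsilon^2$. Since $\operatorname{div}_\mu Z_w=0$, this contradicts Proposition 4.1. ∎

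Let $g\in\bar\Omega$ be given by Lemma 5.2. Paths in $\Omega$ meet the discriminant only in saddle walls, which proves the first assertion of Theorem B.

Every real zero of $g$ is a nondegenerate minimum. So a small ball about $g$ in the space of all real forms meets no wall of maximum type. This ball contains points of $\Omega^\circ$. It also contains an open set of positive definite forms, near $g+\varepsilon(x^2+y^2+s^2)^k$.

Hence $f_1$ is joined to a nonsingular positive definite form by a generic path with no wall of maximum type. The positive definite forms constitute a convex set that meets no wall. The second assertion follows. ∎

## 6. Proof of Theorem C

Notation in this section is independent of the preceding sections. Let $R$ be the fixed surface of $\sigma$ and $q:X\to Y$ the quotient map. By averaging, choose a $\sigma$-invariant Kähler metric $g$. Its Kähler form satisfies $\sigma^*\omega=-\omega$, and $R$ is totally geodesic and totally real.

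The invariant self-dual harmonic forms are the forms $\operatorname{Re}\Theta$, where $\Theta$ is a holomorphic 2-form with $\sigma^*\Theta=\bar\Theta$. Hence $b^+(Y)=p_g(X)$.

Fix a spin$^c$ structure $\mathfrak s$ on $Y$ and such a form $\Theta\ne0$. Put $\eta=\operatorname{Re}\Theta$. After changing the sign of $\Theta$ if necessary,
$$\int_X q^*c_1(\mathfrak s)\wedge\eta\ \ge\ 0.\tag{6}$$
Both $g$ and $\eta$ descend to $Y\setminus R$.

Let $r$ be the distance from $R$, and put $N_t=\{r<t\}\subset Y$. Fix a small $t_0$, and let $p:N_{t_0}\to R$ be the normal projection. Below, $C$ and $c$ are positive constants independent of $\varepsilon$.

**Lemma 6.1.** *For small $\varepsilon>0$ there are a smooth metric $g_\varepsilon$ and a smooth closed 2-form $\eta_\varepsilon$ on $Y$ with the following properties.*

1. *They equal $g$ and $\eta$ outside $N_{2\varepsilon}$.*
2. *$\operatorname{scal}(g_\varepsilon)\ge-C$, $\operatorname{Vol}(g_\varepsilon)\le C$ and $|\eta_\varepsilon|_{g_\varepsilon}\le C$.*
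3. *$q^*\eta_\varepsilon$ is cohomologous to $\eta$.*
4. *On $N_{t_0}$, the metric $g_\varepsilon$ is uniformly equivalent to a metric for which $p$ is a Riemannian submersion onto $(R,g|_R)$. The discs $D_{x,t}=p^{-1}(x)\cap N_t$ have area at most $Ct^2$ for $2\varepsilon\le t\le t_0$.*

*Proof.* Use the normal exponential map. Let $\vartheta$ be the connection form, defined up to sign and of period $2\pi$, on the quotient of the unit normal bundle by $\pm1$. Consider
$$g_0=dr^2+(r/2)^2\vartheta^2+p^*(g|_R).$$
Its lift to $X$ is smooth. Because $R$ is totally geodesic, $g-g_0$ vanishes to second order along $R$ in $X$.

Let $\chi$ be a cutoff equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. On $X$, the invariant metrics $g+\chi(r/\varepsilon)(g_0-g)$ are bounded in $C^2$ and converge to $g$ in $C^0$. So their curvature is uniformly bounded. They equal $g_0$ for $r\le\varepsilon$.

On $N_\varepsilon\subset Y$, replace $g_0$ by
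$$du^2+\rho(u)^2\vartheta^2+p^*(g|_R),\qquad \varepsilon/4\le u\le\varepsilon .$$
Here $\rho$ is smooth and concave, equals $u-\varepsilon/4$ near $u=\varepsilon/4$, and equals $u/2$ near $u=\varepsilon$. This is a smooth metric on the disc bundle. We identify that bundle with $N_\varepsilon$ by a radial diffeomorphism with $u=r$ near the boundary. The scalar curvature is
$$\operatorname{scal}(g|_R)-2\rho''/\rho-\tfrac12\rho^2|d\vartheta|^2\ \ge\ -C .$$
This defines $g_\varepsilon$, and property 4 follows from the formulas.

Near $R$ in $X$, the radial homotopy formula gives $\eta-p^*(\eta|_R)=d\zeta$ with $\zeta$ invariant and $|\zeta|\le Cr$. Put $\eta_\varepsilon=\eta-d(\chi(r/\varepsilon)\zeta)$. This form is uniformly bounded and equals $p^*(\eta|_R)$ for $r\le\varepsilon$. So it descends smoothly to $Y$ and has the required properties. ∎

With the conventions of [Mo], consider the equations on $(Y,g_\varepsilon,\mathfrak s)$:
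$$D_A\Phi=0,\qquad F_A^+=Q(\Phi)+i\eta_\varepsilon^+ .\tag{7}$$
Here $A$ is a connection on the determinant line and $Q$ is the usual quadratic map. We show that (7) has no solutions for small $\varepsilon$. Suppose instead that there are solutions $(A_\varepsilon,\Phi_\varepsilon)$ along a sequence $\varepsilon\to0$.

**Step 1: passing to a limit.** The Weitzenböck formula, the maximum principle and property 2 bound $\sup|\Phi_\varepsilon|$ and $\|\nabla\Phi_\varepsilon\|_{L^2}$. The curvature equation then bounds $\|F^+_{A_\varepsilon}\|_{L^2}$. Since $\|F^-\|^2=\|F^+\|^2-4\pi^2c_1(\mathfrak s)^2$, we obtain
$$\sup|\Phi_\varepsilon|+\|\nabla\Phi_\varepsilon\|_{L^2}+\|F_{A_\varepsilon}\|_{L^2}\le C.\tag{8}$$

By interior compactness [KM, §5], a subsequence converges in $C^\infty_{\rm loc}(Y\setminus R)$ after gauge transformations. Pull the limit back to $X\setminus R$. It is a solution $(A,\Phi)$ for the Kähler metric $g$ and the perturbation $\eta$, and it satisfies the bounds (8).

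The contribution of $N_t$ to $\int_Y iF_{A_\varepsilon}\wedge\eta_\varepsilon$ is $O(t)$, uniformly in $\varepsilon\le t/2$. So property 3 and (6) give
$$\int_{X\setminus R}iF_A\wedge\eta=2\pi\int_Xq^*c_1(\mathfrak s)\wedge\eta\ \ge\ 0.\tag{9}$$

**Step 2: a lower bound for the spinor.** On $X\setminus R$, write $S^+=E\oplus(E\otimes\Lambda^{0,2})$ and $\Phi=(\alpha,\beta)$. Let $B$ be the induced connection on $E$, so that $F_B^{0,2}=\frac12F_A^{0,2}$. The equations give
$$\bar\partial_B\alpha+\bar\partial_B^*\beta=0,\qquad F_A^{0,2}=\tfrac12\bar\alpha\beta+i\eta^{0,2}$$
(see [Mo, Chapter 7]). Applying $\bar\partial_B$ to the first equation yields
$$F_B^{0,2}\alpha+\bar\partial_B\bar\partial_B^*\beta=0.$$

Since $R$ has codimension 2, there are cutoffs $0\le\chi_n\le1$, compactly supported in $X\setminus R$, with $\chi_n\to1$ pointwise and $\|d\chi_n\|_{L^2}\to0$. Pair the last equation with $\chi_n\beta$ and integrate by parts. The error term is at most $C\|d\chi_n\|_{L^2}\|\nabla\Phi\|_{L^2}\sup|\Phi|$, which tends to zero. Substituting $\bar\alpha\beta=2(F_A^{0,2}-i\eta^{0,2})$ and taking real parts, we find
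$$\|F_A^{0,2}\|^2+\|\bar\partial_B^*\beta\|^2+\tfrac12\int_{X\setminus R}iF_A\wedge\eta=0 .$$
By (9), $F_A^{0,2}=0$. Thus $\bar\alpha\beta=-2i\eta^{0,2}$, and
$$|\Phi|^2\ge c\,|\Theta|\quad\text{on }X\setminus R .\tag{10}$$

**Step 3: holonomy around the real locus.** The surface $R$ is nonempty and totally real, so $\Theta$, as a section of the canonical bundle, does not vanish identically along it. Choose a closed disc $W\subset R$ and shrink $t_0$ so that $|\Theta|\ge c$ on $p^{-1}(W)$.

By property 4, Cauchy–Schwarz and (8),
$$\int_W\Big(\int_{D_{x,t}}|F_{A_\varepsilon}|\Big)^2dx\le Ct^2\qquad(2\varepsilon\le t\le t_0).$$
Fix $t$ so small that, for all small $\varepsilon$, the set
$$W_\varepsilon=\Big\{x\in W:\int_{D_{x,t}}|F_{A_\varepsilon}|\le1\Big\}$$
has at least half the area of $W$.

Let $x\in W_\varepsilon$ and $2\varepsilon<r\le t$. Let $H\in U(2)$ be the holonomy of $S^+$ around the circle $\partial D_{x,r}$. Then $\det H=e^{i\phi}$ with $|\phi|\le1$.

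This circle lifts to an arc in $X$ from a point $y$ to $\sigma(y)$. The form $\omega$ is parallel and $\sigma^*\omega=-\omega$, so the Levi-Civita holonomy around the circle sends $\omega$ to $-\omega$. Therefore $H$ anticommutes with Clifford multiplication by $\omega$, which is invertible on $S^+$. It follows that $\operatorname{tr}H=0$.

The eigenvalues of $H$ are thus $\pm ie^{i\phi/2}$, and both are at distance at least 1 from 1. At every point of the circle,
$$|\Phi_\varepsilon|\le|H\Phi_\varepsilon-\Phi_\varepsilon|\le\int_{\partial D_{x,r}}|\nabla\Phi_\varepsilon| .$$
The circle has length at most $Cr$, so
$$\int_{\partial D_{x,r}}|\nabla\Phi_\varepsilon|^2\ \ge\ \frac cr\,\min_{\partial D_{x,r}}|\Phi_\varepsilon|^2 .$$

Fix $0<\tau<t$. By (10) and local convergence, $|\Phi_\varepsilon|^2\ge c$ on $p^{-1}(W)\cap\{\tau\le r\le t\}$ for all sufficiently small $\varepsilon$, with $c$ independent of $\tau$. Integrating over $x\in W_\varepsilon$ and $\tau\le r\le t$ gives
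$$\int_Y|\nabla\Phi_\varepsilon|^2\ \ge\ c\log(t/\tau).$$
For small $\tau$ this contradicts (8).

So (7) has no solutions for small $\varepsilon$. When $b^+(Y)>1$, the Seiberg–Witten invariants do not depend on the metric or the perturbation, and therefore they all vanish. ∎
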